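\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\mathsf s}
\newcommand{\lp}{\mathsf p}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Lines of curvature at an isolated umbilic]{The classification of lines of curvature at isolated umbilics of analytic and o-minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{umbilic, elliptic sector, principal foliation, toric modification, o-minimal structure}
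\subjclass[2020]{Primary: 53A05, Secondary: 34C05, 03C64, 14P15}

\begin{abstract}
We determine which arrangements of sectors the lines of curvature can form at an isolated umbilic of a real analytic surface. Elliptic sectors never occur, and every arrangement of hyperbolic and parabolic sectors does. The examples are obtained from a degenerate face function and a second toric modification. The absence of elliptic sectors is proved for all $C^2$ surfaces definable in an o-minimal structure. As a consequence the Carath\'eodory conjecture, which fails for general smooth surfaces, holds in this class.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R^3$ be a surface of class $C^2$. A point of $S$ is an {\it umbilic} if the two principal curvatures agree there. Around an isolated umbilic $o$ the principal directions form two line fields. Their integral curves, the lines of curvature, are the leaves of the two {\it principal foliations}. Both fields have the same index at $o$, which we write $\ind(o)\in\frac12\Z$. A finer invariant is the arrangement of hyperbolic, parabolic and elliptic sectors. If there are $h$ hyperbolic and $e$ elliptic sectors, then Bendixson's formula reads $\ind(o)=1+(e-h)/2$.

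The problem of finding the possible arrangements goes back to Darboux~\cite{darboux}, who described the three generic ones. His result was extended to finite smoothness in~\cite{sg}, and some degenerate cases are treated in~\cite{gullstrand,gsg}. For arbitrary analytic umbilics, the main known restriction is Hamburger's inequality $\ind(o)\le1$~\cite{hamburger}. It implies the Carath\'eodory conjecture for analytic surfaces: a closed surface of genus zero has at least two umbilics. Its long proof has been revisited in~\cite{bol,klotz,titus,ivanov,guckenheimer}; see~\cite{gh} for the history. The inequality says only that $e\le h$. The stronger question, whether an elliptic sector can occur at all, was studied by Lazarovici~\cite{lazarovici} and Smyth~\cite{smyth}. To our knowledge it has remained open for analytic surfaces. Without analyticity, Hamburger's inequality was known under additional hypotheses, such as a \L ojasiewicz inequality~\cite{gms}; see also~\cite{sx,ando}. Some hypothesis is needed, since $C^\infty$ counterexamples to it and to the Carath\'eodory conjecture were announced in 2026. Ando and Umehara~\cite{au} give an account of these and a simpler construction.

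In this paper we find all possible arrangements. Our analysis of sectors resembles the approach of Ishikawa, Nguyen and Pham~\cite{inp} to the fibers of a real polynomial at infinity. They cut a neighborhood of a divisor along the branches of one fiber, attach signs to the pieces, and decide whether nearby curves ``cleave'' or ``vanish'' by following their ends. Where a face function degenerates, they apply further toric modifications, a device we borrow for Theorem~\ref{thm2}. In our problem a cleaving family is a hyperbolic sector and a vanishing family of loops is an elliptic sector. Lines of curvature are not given as fibers of a function, so the signs must come from elsewhere. We take them from the function which measures the deviation of $S$ from its osculating sphere.

We need a few definitions. We call $S$ {\it tame} if it is locally the graph of a function definable in some o-minimal expansion of the real field~\cite{vdd,vddm}. Analytic, semialgebraic and subanalytic surfaces are tame. So are graphs of functions built from polynomials, exponentials and logarithms, which may have infinite order of contact with a sphere.

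Consider a region bounded by two half-leaves tending to $o$, and the leaves in its interior which pass sufficiently near $o$. The region is a {\it hyperbolic sector} if all these leaves exit a fixed neighborhood of $o$ in both directions. It is a {\it parabolic sector} if they all do so in one direction and tend to $o$ in the other. If the latter holds on a whole punctured neighborhood, the foliation is a {\it node}. An {\it elliptic sector} is filled by nested leaves tending to $o$ at both ends. The foliation is {\it monodromic} if the leaves near $o$ turn around $o$ and define a return map.

\begin{thm}\label{thm1}
Let $o$ be an isolated umbilic of a tame $C^2$ surface. Then the principal line fields are uniquely integrable near $o$, and some neighborhood of $o$ contains no line of curvature tending to $o$ at both ends. More precisely, the integer $h=2-2\ind(o)$ is non-negative and the following holds.
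\begin{itemize}
\item[(i)] If $h=0$, then each principal foliation is a node or is monodromic.
\item[(ii)] If $h>0$, then each principal foliation has $h$ hyperbolic sectors, and two consecutive ones are separated by a single half-leaf or by a parabolic sector. The separating pieces of the two foliations alternate around $o$.
\end{itemize}
\end{thm}

In case~(ii), go once around $o$ and write $\ls$ for each single half-leaf and $\lp$ for each parabolic sector. This gives a cyclic word of length $2h$, the {\it word} of $o$. The three umbilics of Darboux have the words $\ls\ls$, $\lp\lp$ and $\ls^6$.

\begin{thm}\label{thm2}
Every cyclic word of positive even length in $\ls$ and $\lp$ is the word of an isolated umbilic of a real analytic surface. The surface can be chosen to have a rational parametrization.
\end{thm}

The arrangement of sectors of a $C^1$ foliation determines its germ up to homeomorphism~\cite[Chapter~VIII]{algm}. Hence, apart from the monodromic case, the two theorems give the topological classification of principal foliations at isolated analytic umbilics. There is the node, and there is one type for each non-empty word in $\ls$ and $\lp$, up to rotation and reflection. We do not study the return map in the monodromic case.

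The same method bounds the index. Suppose that the principal curvatures at $o$ are not zero, which can be arranged by an inversion. Let $b(o)$ be the number of half-branches at $o$ of the set of points whose tangent planes touch the osculating sphere of $o$.

\begin{thm}\label{thm3}
At such an isolated umbilic of a tame $C^2$ surface,
\[
\ind(o)\le 1-\frac{b(o)}4 .
\]
Every tame $C^2$ immersed sphere in $\R^3$ has at least two umbilics.
\end{thm}

Thus no counterexample to the Carath\'eodory conjecture is definable in an o-minimal structure. Hamburger's theorem is not used in the proofs.

Section~2 reduces the problem to the Hessian of a function and defines the level of an arc. Section~3 shows that the levels of lines of curvature are monotone, deduces Theorem~\ref{thm1}, and ends with two examples. Theorems~\ref{thm2} and~\ref{thm3} are proved in Sections~4 and~5.

\section{Preliminaries}

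\subsection{The Bonnet function}

The following reduction is classical. We include the proof to keep track of the regularity.

\begin{lemma}\label{bonnet}
Let $o$ be an umbilic of a tame $C^2$ surface. There are a $C^1$ chart $z\in\R^2$ centered at $o$ and a definable $C^2$ function $f(z)$, with vanishing $2$-jet at $0$, such that the principal directions are the eigendirections of $\Hess f$. Conversely, every polynomial $f$ with vanishing $2$-jet arises in this way from an analytic surface with a rational parametrization.
\end{lemma}

\begin{proof}
Inversions preserve principal directions, so we may assume that the curvature at $o$ is not zero. After a rotation, we parametrize the surface by its unit normal
\[
n(z)=\frac{(2z,\ |z|^2-1)}{1+|z|^2}
\]
with $z$ near $0$. Write the parametrization as $P=(X,Z)\in\R^2\times\R$. It is definable and $C^1$. Put $\varphi=z\cdot X+\frac12(|z|^2-1)Z$. The equation $n\cdot dP=0$ is equivalent to $\nabla\varphi=X+Zz$, so $\varphi$ is $C^2$.

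The linear map $\Pi_z(X,Z)=X+Zz$ is injective on $n(z)^\perp$, and $\Pi_z n(z)=z$. Differentiating $\Pi_zP=\nabla\varphi$ and $\Pi_zn=z$ gives
\[
\Pi_z\,dP=(\Hess\varphi-Z\cdot I)\,dz,\qquad \Pi_z\,dn=\frac{2\,dz}{1+|z|^2}.
\]
So $dP(v)$ and $dn(v)$ are parallel exactly when $v$ is an eigenvector of $\Hess\varphi$. In particular $\Hess\varphi(0)$ is scalar. Subtracting from $\varphi$ its Taylor polynomial of degree two gives $f$.

Conversely, given $f$, put
\[
\varphi=f+\tfrac12|z|^2,\qquad Z=\frac{2(z\cdot\nabla\varphi-\varphi)}{1+|z|^2},\qquad X=\nabla\varphi-Zz .
\]
All the identities above hold, and they show that $P$ is an immersion at $0$.
\end{proof}

Note that $2\varphi/(1+|z|^2)=n\cdot P$ is the support function, and that the subtracted Taylor polynomial is the function $\varphi$ of the osculating sphere. Hence $b(o)$ is the number of half-branches of $f=0$.

From now on $H=\Hess f$. Off the origin it has distinct eigenvalues $\lambda_+>\lambda_-$, both tending to $0$ at the origin. We write $\F_+$ and $\F_-$ for the eigenline fields. Since the umbilic is isolated, the set $f=0$ has empty interior.

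\subsection{Arcs and sectors}

All statements concern a sufficiently small punctured disc. We use polar coordinates $(r,\theta)$ on its universal cover, so $\theta\in\R$. We need four facts. The first three are in~\cite{vdd,vddm}.

\begin{itemize}
\item[(F1)] A definable function of $r$ is, near $r=0$, monotone, of constant sign, and $C^k$ for any given $k$.
\item[(F2)] Given finitely many definable subsets and functions in the plane, there is a decomposition into finitely many $C^k$ cells, compatible with the subsets, such that the functions are $C^k$ on each cell.
\item[(F3)] If $Y$ is definable and non-empty, then $\dim(\overline Y\setminus Y)<\dim Y$.
\item[(F4)] The structure has an o-minimal expansion, its Pfaffian closure~\cite{speissegger}, with the following property. If $G$ is a definable $C^1$ function on an open subset of $\R^2$, then every solution of $y'=G(x,y)$ on an open interval is definable.
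\end{itemize}
We work in the Pfaffian closure. In particular, polar coordinates are definable on bounded ranges of $\theta$.

An {\it arc} is the germ at $r=0$ of a curve $\theta=\sigma(r)$, where $\sigma$ is bounded and definable. By~(F1), arcs are totally ordered and $r\sigma'(r)$ has a limit. This limit is $0$ because $\sigma$ is bounded. So the tangent of an arc tends to the radial direction. We denote by $T$ the unit tangent pointing away from the origin, and by $\nu$ its rotation through $+\pi/2$.

For $\sigma<\tau$, the {\it sector} $(\sigma,\tau)$ is the set $\sigma(r)<\theta<\tau(r)$. Its first side is $\sigma$ and its second side is $\tau$. By~(F2), any sector can be cut along finitely many arcs so that given definable functions are $C^k$ and of constant sign on each piece. For analytic functions these arcs are the real Puiseux branches, obtained by successive toric modifications.

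The next lemma is needed only when $f$ is not $C^3$ off the origin.

\begin{lemma}\label{unique}
The fields $\F_\pm$ are uniquely integrable near the origin.
\end{lemma}

\begin{proof}
Off finitely many arcs in the disc, $f$ is $C^3$ and the fields are $C^1$. Let $\sigma$ be one of these arcs and let $z(r)$ be its parametrization. We may assume that it is $C^3$, and that the field considered is everywhere tangent or everywhere transverse to it. Use the coordinates $(r,t)\mapsto z(r)+t\nu(r)$ near $\sigma$.

Let $G(r,t)$ be continuous and definable, and $C^1$ for $t\ne0$. We claim that $G_r$ is bounded near $(r,0)$ for all but finitely many $r$. The limit values of $\arctan G_r$ at $(r,0)$ from the side $t>0$ form an interval. By~(F3), applied to the graph, this interval is a point for all but finitely many $r$. So $G_r$ extends continuously to these points, with values in $[-\infty,\infty]$. By the mean value theorem, the extension is not infinite on a whole interval. Being definable, it is infinite at only finitely many points. The side $t<0$ is the same, and the claim follows. We shrink the disc to exclude the exceptional points.

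In the transverse case the integral curves solve $dr/dt=G(r,t)$ with such a $G$. It is locally Lipschitz in $r$, which gives uniqueness.

In the tangent case put $K(r,t)=H(T(r),\nu(r))$, with $H$ evaluated at the point $(r,t)$. Then $K(r,0)=0$. The coordinate field $\partial_r$ equals $cT$ with $c>0$. For $t\ne0$, the symmetry of third derivatives gives
\[
c\,K_t=\partial_r\bigl(H(\nu,\nu)\bigr)-2H(\nu,\nu').
\]
By the claim, $K=O(|t|)$ locally. As the eigenvalues are distinct, the integral curves satisfy $dt/dr=O(|K|)=O(|t|)$. By Gronwall's inequality, no other integral curve meets $\sigma$.
\end{proof}

\subsection{Levels}

Choose a continuous function $\alpha(r,\theta)$ such that $\F_+$ has the direction angle $\theta+\alpha$. With $D=r\partial_r$, the Hessian in the polar frame gives
\begin{equation}\label{AB}
\begin{gathered}
(\lambda_+-\lambda_-)e^{2i\alpha}=A+iB,\\
r^2A=D(D-2)f-f_{\theta\theta},\qquad r^2B=2(D-1)f_\theta .
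\end{gathered}
\end{equation}
Along an arc $\sigma$, the angle from $T$ to $\F_+$ is $\beta=\alpha-\arctan(r\sigma')$. We have $\beta-\alpha\to0$ and
\begin{equation}\label{mixed}
2H(T,\nu)=(\lambda_+-\lambda_-)\sin2\beta .
\end{equation}
By~(F1), $\sin2\beta$ is identically zero or has a constant sign.

\begin{dfn}
The {\it level} of $\sigma$ is $\ell(\sigma)=k$ if $\beta\equiv k\pi/2$, and $\ell(\sigma)=k+\frac12$ if $k\pi/2<\beta<(k+1)\pi/2$, where $k\in\Z$. An arc of integer level is called {\it principal}.
\end{dfn}

A principal arc is a half-leaf of $\F_+$ if its level is even, and of $\F_-$ if its level is odd. One turn adds $2\pi(\ind(o)-1)$ to $\alpha$. Hence, with $h=2-2\ind(o)$,
\begin{equation}\label{turn}
\ell(\sigma+2\pi)=\ell(\sigma)-2h .
\end{equation}

\section{Proof of Theorem~\ref{thm1} and examples}

The main step is the following restriction on levels.

\begin{prop}\label{mono}
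If $\sigma<\tau$, then there is no integer $k$ with $\ell(\sigma)\le k$ and $\ell(\tau)\ge k+1$. In particular, the level is non-increasing on the ordered set of principal arcs.
\end{prop}

Two lemmas relate the level to the sign of $f$.

\begin{lemma}\label{trap}
Let $\sigma<\tau$ and let $k$ be an integer with $\ell(\sigma)\le k\le\ell(\tau)$. Then $(-1)^kf>0$ on some arc strictly between $\sigma$ and $\tau$.
\end{lemma}

\begin{proof}
Let $V$ be the unit vector field with direction angle $\theta+\alpha-k\pi/2$. It is an eigenvector field of $H$. Let $\lambda$ be its eigenvalue and $\mu$ the other one, so that $(-1)^k(\lambda-\mu)>0$.

Cut the sector along arcs $\sigma=\sigma_0<\dots<\sigma_N=\tau$ so that, on each open piece, $f$ is $C^3$, the sign of $\dv V$ is constant, and $\alpha$ lies in a closed interval of length $\pi/8$. Let $i\ge0$ be the first index with $\ell(\sigma_{i+1})\ge k$. Then $\ell(\sigma_i)\le k$. Put $\Sigma=(\sigma_i,\sigma_{i+1})$.

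Since $\beta-\alpha\to0$ on both sides, we have $|\alpha-k\pi/2|\le\pi/8$ on the closure of $\Sigma$. Thus the radial component of $V$ is at least $\cos(\pi/8)$. The angle from $T$ to $V$ is $\beta-k\pi/2$. It lies in $(-\pi/2,0]$ on $\sigma_i$ and in $[0,\pi/2)$ on $\sigma_{i+1}$. So along each side $V$ is everywhere tangent or points strictly out of $\Sigma$.

Fix a small $\rho$ and consider the outward flux of $V$ from $\Sigma\cap\{\delta<r<\rho\}$. It is non-negative through the sides, a positive constant through $r=\rho$, and $O(\delta)$ through $r=\delta$. The total is positive for small $\delta$. As $V$ is continuous, it stays positive when the sides are moved slightly into $\Sigma$. By the divergence theorem, $\dv V>0$ somewhere on $\Sigma$, hence everywhere on $\Sigma$.

Now follow a trajectory of $-V$ from a point of $\Sigma$. It cannot reach a transverse side. By Lemma~\ref{unique} it cannot reach a tangent side. So it tends to the origin inside $\Sigma$ as a graph over $r$, and by~(F4) it is an arc $\gamma$. Parametrize $\gamma$ by the arc length $s$ from the origin, so that $\gamma'=V$.

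Substitute $H=\mu I+(\lambda-\mu)V\otimes V$ in the identity $\dv H=\nabla\operatorname{tr}H$, and take the scalar product with $V$. The result is the Codazzi equation
\[
V\cdot\nabla\mu=(\lambda-\mu)\dv V .
\]
So $(-1)^k\mu$ is strictly increasing along $\gamma$. It tends to $0$ at the origin, and therefore $(-1)^k\lambda>(-1)^k\mu>0$ on $\gamma$. Finally, $(\nabla f\circ\gamma)'=\lambda\gamma'$ and $\nabla f(0)=0$ give
\[
\frac{d}{ds}f(\gamma(s))=\int_0^s\lambda(\gamma(t))\ \gamma'(t)\cdot\gamma'(s)\,dt .
\]
The tangent $\gamma'$ has a limit at $0$, so the scalar product is positive for small $s$. Since $f(0)=0$, we obtain $(-1)^kf>0$ on $\gamma$.
\end{proof}

\begin{lemma}\label{zero}
On an arc along which $f=0$, the normal derivative $f_\nu$ has the same sign, possibly zero, as $\sin2\beta$.
\end{lemma}

\begin{proof}
Differentiate with respect to arc length. Since $\nu'$ is parallel to $T$ and $\nabla f\cdot T=0$, we have $(\nabla f\cdot\nu)'=H(T,\nu)$. Integrate from the origin and use~\eqref{mixed}.
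\end{proof}

\begin{proof}[Proof of Proposition~\ref{mono}]
Suppose that such a $k$ exists. Let $\sigma=\tau_0<\dots<\tau_N=\tau$, where $\tau_1,\dots,\tau_{N-1}$ are the branches of $f=0$ in $(\sigma,\tau)$. Then $f$ has a constant non-zero sign on each $(\tau_i,\tau_{i+1})$.

Let $j$ be the first index with $\ell(\tau_j)\ge k+1$, and let $i$ be the last index before $j$ with $\ell(\tau_i)\le k$. By Lemma~\ref{trap}, the sign of $f$ is $(-1)^k$ on $(\tau_i,\tau_{i+1})$ and $(-1)^{k+1}$ on $(\tau_{j-1},\tau_j)$. Hence $i<j-1$. So $\tau_{j-1}$ is a branch of $f=0$ of level $k+\frac12$. By Lemma~\ref{zero}, $f_\nu$ has the sign $(-1)^k$ on it. Then $f$ has the sign $(-1)^k$ on $(\tau_{j-1},\tau_j)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Unique integrability is Lemma~\ref{unique}, and it implies that leaves depend continuously on their initial points. The inequality $h\ge0$ follows from~\eqref{turn} and Proposition~\ref{mono}. We describe $\F_+$. For $\F_-$, read ``odd'' for ``even''.

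Let $\omega\in[0,\pi/2]$ be the angle between $\F_+$ and the radial line. Choose $a\in(0,\pi/2)$ such that the set $\omega=a$ has empty interior. In the disc this set is a finite union of arcs. If it is empty, then $\alpha$ is bounded and $h=0$. In that case $\F_+$ is a node if $\omega<a$, and is monodromic if $\omega>a$.

Otherwise these arcs, which are transverse to $\F_+$, cut the cover into sectors of two kinds.

In a {\it circular} sector, $k\pi/2+a<\alpha<(k+2)\pi/2-a$ for some even $k$. The levels of both sides lie between $k$ and $k+2$. The leaves are graphs over $\theta$ with $|d\log r/d\theta|\le\cot a$. So those near the origin cross the sector from one side to the other.

In a {\it radial} sector, $|\alpha-k\pi/2|<a$ for some even $k$. Each side has level $k\pm\frac12$, and the leaves are graphs over $r$. Follow them towards the origin. They enter the sector through a first side of level $k-\frac12$ or a second side of level $k+\frac12$. We call such a side an {\it entrance}, and any other side an {\it exit}.

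A leaf which never leaves a radial sector is a principal arc of level $k$. Indeed, it meets a transverse arc at most once, since all crossings have the same direction. So near the origin it coincides with one of the finitely many arcs where $f$ is not $C^3$, or it avoids them and~(F4) applies.

Call a sector {\it singular} if it contains a principal arc of $\F_+$. Such a sector is radial. A radial sector with two entrances is singular. So is one with two exits: on a cross-section $r=\rho$, the points whose leaves exit through the respective sides form disjoint non-empty open sets, which cannot cover it. Thus a non-singular radial sector has one entrance and one exit. Its sides have the same level, and its leaves near the origin cross from one side to the other.

We have shown that in every non-singular sector the leaves define a homeomorphism between the germs of the sides, and that the levels of the sides lie between the same two consecutive even integers. If no sector is singular, it follows that $\F_+$ is monodromic and $h=0$. Since the return map of a monodromic foliation is monotone, none of its leaves near the origin tends to the origin at both ends.

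Next take a singular sector, a principal arc $\gamma$ of $\F_+$ in it, and one of its sides $\tau$. If $\tau$ is an entrance, then all leaves between $\gamma$ and $\tau$ tend to the origin. If $\tau$ is an exit, the points of a fixed cross-section $r=\rho$ whose leaves exit through $\tau$ form a relatively open interval adjacent to $\tau$. The leaf through its other endpoint is a principal arc $\gamma_\tau$, the one nearest to $\tau$. Every leaf between $\gamma_\tau$ and $\tau$ reaches $r=\rho$ in one direction and crosses $\tau$ in the other.

Let $\Sigma$ and $\Sigma'$ be consecutive singular sectors, with even integers $k$ and $k'$. Let $\tau$ be the second side of $\Sigma$ and $\tau'$ the first side of $\Sigma'$. The leaves meeting $\tau$ near the origin continue to $\tau'$, and there is no even integer between $\ell(\tau)$ and $\ell(\tau')$. There are three cases.
\begin{itemize}
\item[(1)] Both sides are entrances. Then $\ell(\tau)=k+\frac12$ and $\ell(\tau')=k'-\frac12$, so $k'=k+2$. The leaves would form an elliptic sector. Proposition~\ref{mono}, applied to principal arcs in $\Sigma$ and $\Sigma'$, excludes this case.
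\item[(2)] Both sides are exits. Then $k'=k-2$, and the region between $\gamma_\tau$ and $\gamma_{\tau'}$ is a hyperbolic sector.
\item[(3)] One side is an entrance and the other an exit. Then $k'=k$. The leaves tend to the origin at one end and reach $r=\rho$ at the other.
\end{itemize}
By~\eqref{turn}, case~(2) occurs $h$ times in one turn.

Outside the hyperbolic sectors, every leaf passing near the origin tends to it at one end, inside a singular sector. Followed outwards, the leaf stays in that sector up to $r=\rho$, or crosses an entrance outside a fixed disc, or belongs to a family as in~(3). In each case it exits a fixed disc. If $h=0$, then $\F_+$ is therefore a node. If $h>0$, then the piece between two consecutive hyperbolic sectors is a single principal arc or a parabolic sector.

In the latter case there is one such piece for each even $k$. It is bounded by principal arcs of level $k$ and contains all principal arcs of that level. The pieces of $\F_-$ correspond to the odd $k$. By Proposition~\ref{mono} all the pieces are ordered by decreasing level, so they alternate.
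\end{proof}

The proof also shows how to read off the word when $h>0$:
\begin{equation}\label{letter}
\text{\it the letter of level $k$ is $\ls$ if and only if exactly one principal arc has level $k$.}
\end{equation}

\begin{ex}
For $f=r^4$ and for $f=e^{-1/r^2}$ we have $B=0$ and $A>0$ near the origin. The leaves of $\F_+$ are rays and those of $\F_-$ are circles. So both alternatives in Theorem~\ref{thm1}~(i) occur. The second function is definable, and its umbilic satisfies no \L ojasiewicz inequality.
\end{ex}

\begin{ex}
Proposition~\ref{mono} fails if $f$ has only a H\"older continuous gradient at the origin. The following is a semialgebraic variant of a construction in~\cite{afu}. Fix an integer $n\ge1$, a rational number $a\in(0,\frac12)$, and an integer $N$ with $(2N+1)a^2>n^2$. Put
\[
f=r^2\psi(t),\qquad t=r^{-a}\cos n\theta,\qquad \psi(t)=\int_0^t(1+u^2)^{-N-1/2}\,du .
\]
This function is semialgebraic, because $\psi$ is a polynomial in $t/\sqrt{1+t^2}$. Its Hessian is $O(r^{-2a})$, so it is of class $C^{1,1-2a}$. By~\eqref{AB},
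\[
B=-2nr^{-a}\sin n\theta\,\bigl((1-a)\psi'-at\psi''\bigr),
\]
and the last factor is positive. On the rays $\sin n\theta=0$,
\[
A=t\psi'\Bigl(n^2-2a+a^2-\frac{(2N+1)a^2t^2}{1+t^2}\Bigr).
\]
So $AB_\theta>0$ on all $2n$ rays for small $r$, and $\alpha$ increases by $\pi/2$ from each ray to the next. The index is $1+n/2$.
\end{ex}

\section{Proof of Theorem~\ref{thm2}}

By Lemma~\ref{bonnet} it suffices to find a polynomial $f$. A homogeneous polynomial behaves alike on opposite rays, so it gives only symmetric words. We choose the leading form so that the face function of $A+iB$ vanishes at selected points of the divisor $r=0$. A second toric modification at these points then depends on higher terms, which can distinguish opposite rays.

Let $m\ge3$ and consider a polynomial
\[
f=r^mg_0(\theta)+r^{m+1}g_1(\theta)+r^{m+2}g_2(\theta).
\]
Assume that $g_0$ is a Morse function, that $g_1,g_1',g_2,g_2'$ vanish at its critical points, and that each critical point $c$ is of one of the following kinds.
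\begin{itemize}
\item A {\it crest}: $g_0(c)g_0''(c)<0$. Put $q=0$ and $A_c=m(m-2)g_0(c)-g_0''(c)$.
\item A {\it trough}: $g_0''(c)=m(m-2)g_0(c)$ and $(g_1''(c),g_2''(c))\ne(0,0)$. Let $q\in\{1,2\}$ be the first index with $g_q''(c)\ne0$, and put $A_c=-g_q''(c)$.
\end{itemize}
Call the ray $\theta=c$ {\it falling} if $A_cg_0''(c)<0$, and {\it rising} if $A_cg_0''(c)>0$. The ray of a crest is always falling.

\begin{lemma}\label{rays}
The umbilic is isolated, and the rays $\theta=c$ are principal arcs. Moreover:
\begin{itemize}
\item[(1)] If two consecutive rays are falling, then the level drops by $1$ between them. If one is falling and the other rising, then they have the same level.
\item[(2)] Every other principal arc has the level of a rising ray.
\end{itemize}
\end{lemma}

\begin{proof}
The quotients $g_j'/g_0'$ are analytic. In the translated coordinate $y=\theta-c$, formula~\eqref{AB} gives
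\begin{equation}\label{local}
\begin{split}
r^{2-m}B&=g_0'(\theta)\bigl(2(m-1)+O(r)\bigr),\\
r^{2-m}A&=A_cr^q\bigl(1+O(r)\bigr)+O(|y|).
\end{split}
\end{equation}
So $B$ vanishes exactly on the rays, where it changes sign, and $A\ne0$ there. This proves the first assertion. Between consecutive rays, $\alpha$ avoids $\frac\pi2\Z$. It crosses this set downwards at a falling ray and upwards at a rising ray. This proves~(1).

Along a principal arc, $B/A=\tan2\alpha\to0$. By~\eqref{local}, its limit direction is a critical point $c$, and $|y|=o(r^q+|y|)$, that is, $y=o(r^q)$. In the toric chart $r=u$, $y=u^qv$, the arc thus tends to the point $u=v=0$. Near that point $A$ is $u^{m-2+q}$ times a unit with the sign of $A_c$, and $B/A$ is $v$ times a unit with the sign of $A_cg_0''(c)$. So the arc has the same level $k$ as the ray.

On the arc, $ry'=\tan(\alpha-k\pi/2)$ has the sign of $B/A$. If the ray is falling, then $yy'\le0$. So $y^2$ is non-increasing in $r$ and tends to $0$ as $r\to0$. Hence $y\equiv0$, which proves~(2).
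\end{proof}

Suppose that no two rising rays are adjacent, and that some two falling rays are. Then $h>0$, and Lemma~\ref{rays} and~\eqref{letter} determine the word as follows. Cut the cyclic sequence of rays between each two adjacent falling rays. A piece consisting of one ray gives $\ls$, and every longer piece gives $\lp$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The word $\ls^{2h}$ is given by $f=r^{h+2}\cos h\theta$, which has $2h$ crests and no trough. So let the word contain $\lp$. Mark its letters alternately with $+$ and $-$.

Suppose first that $\lp$ occurs with both marks. Cut the word just before each $\lp$ whose mark differs from that of the preceding $\lp$. This gives an even number $2R$ of blocks. A block begins with a $\lp$ of some mark $\ve$ and ends with a letter of mark $\ve$. All its letters of mark $-\ve$ are $\ls$. In this block make the following replacements:
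\begin{itemize}
\item an $\ls$ of mark $\ve$ becomes one crest;
\item a $\lp$ becomes $n$ crests separated by $n-1$ rising troughs, for any $n\ge2$;
\item a letter of mark $-\ve$ becomes one falling trough.
\end{itemize}
Each block becomes an alternating sequence of crests and troughs which begins and ends with a crest. Since each block contains a $\lp$, we can arrange that all blocks have the same number $M$ of crests.

If all the letters $\lp$ have the same mark $\ve$, make the same replacements in the whole cyclic word. We can then arrange to get a cyclic alternating sequence of $2M$ crests and $2M$ troughs, for some $M$.

In both cases the resulting sequence of rays yields the given word by the rule above. It remains to realize this sequence. Put
\[
g(\theta)=\prod_{i=1}^L\sin^{n_i}(\theta-\theta_i),\qquad 0\le\theta_1<\dots<\theta_L<\pi .
\]
In the first case the exponents form $R$ groups, each consisting of one $1$ followed by $M-1$ twos. In the second case they are $M$ twos. Since $(\log|g|)''<0$ off the zeros, there is exactly one critical point between two consecutive zeros, and $gg''<0$ there. The other critical points are the double zeros. So $g$ is a Morse function. Its critical points are in the required cyclic order, with the double zeros in the places of the troughs.

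We use Hermite interpolation: on the unit circle, a binary form of degree $d$ can be given arbitrary $2$-jets at $N$ points which are distinct modulo $\pi$, provided that $d\ge3N-1$. Choose such a form $w$, of degree $d\equiv\sum n_i\pmod 2$, with $w=g''$ and $w'=w''=0$ at the double zeros of $g$. For large $m\equiv d\pmod2$, put
\[
g_0=g+\frac{w}{m(m-2)} .
\]
Then $r^mg_0$ is a polynomial. As $m\to\infty$, $g_0$ tends to $g$ in the $C^2$ topology. So for large $m$ it is a Morse function with exactly one critical point near each critical point of $g$, and no others. The double zeros of $g$ remain critical and satisfy $g_0''=m(m-2)g_0$. The remaining critical points are crests.

The number of critical points does not depend on $m$. So for large $m$ we can choose forms $g_1$ and $g_2$, of degrees $m+1$ and $m+2$, which vanish with their first derivatives at all critical points of $g_0$, and whose second derivatives are prescribed at one point of each opposite pair. Under $\theta\mapsto\theta+\pi$, the quotient $g_1''/g_0''$ changes sign and $g_2''/g_0''$ does not. A trough is falling exactly when $g_q''/g_0''>0$ there.

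If one of two opposite troughs is to be falling and the other rising, take $g_1''=\pm g_0''$ at one of them. If both are to be falling, or both rising, take $g_1''=0$ and $g_2''=\pm g_0''$. With the appropriate signs, $f$ has the required sequence of rays.
\end{proof}

\begin{ex}
The shortest word which is not symmetric is $\ls\lp$. In Cartesian coordinates it is given by
\[
f=\tfrac14(x^2+y^2)(x^2+5y^2)+x^3y^2 .
\]
Here $m=4$ and $g_0=\sin^2\theta+\frac14$. There are crests at $\pm\pi/2$, a falling trough at $0$ and a rising trough at $\pi$. The index is $\frac12$, and exactly one of the two foliations has a parabolic sector.
\end{ex}

\section{An upper bound for the index}

We now follow the level along the branches of $f=0$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
If $b(o)=0$, then the inequality is $h\ge0$, which is part of Theorem~\ref{thm1}. Otherwise let $\tau<\tau'$ be consecutive branches of $f=0$ on the cover, and let $\ve$ be the sign of $f$ on $(\tau,\tau')$.

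On $\tau$ we have $\ve f_\nu\ge0$, so $\ve\sin2\beta\ge0$ by Lemma~\ref{zero}. Hence there is a unique integer $k=k(\tau)$ with
\[
(-1)^k=\ve,\qquad k\le\ell(\tau)\le k+1 .
\]
We claim that $k(\tau')\le k(\tau)-1$.

If $\ell(\tau')\ge k+1$, then Lemma~\ref{trap} gives an arc in $(\tau,\tau')$ on which $f$ has the sign $-\ve$, which is impossible. On $\tau'$ we have $\ve f_\nu\le0$, so Lemma~\ref{zero} excludes $\ell(\tau')=k+\frac12$. Therefore
\[
k(\tau')\le\ell(\tau')\le k .
\]
Suppose that $k(\tau')=k$. Then $\ell(\tau')=k$, and $f$ has the sign $\ve$ on both sides of $\tau'$. So $\nabla f=0$ along $\tau'$, the tangent $T$ lies in the kernel of $H$, and $\ve H$ is positive semidefinite there. Thus $T$ belongs to the smaller eigenvalue of $\ve H$. But $\ell(\tau')=k$ and $(-1)^k=\ve$ say that $T$ belongs to the larger one. This contradiction proves the claim.

In one turn, $k(\tau)$ therefore drops by at least $b(o)$. By~\eqref{turn} it drops by exactly $2h=4-4\ind(o)$. This gives the inequality.

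Finally, suppose that a tame $C^2$ immersed sphere has at most one umbilic. By the Poincar\'e--Hopf theorem, the indices of a principal line field add up to $2$. So there is exactly one umbilic, and its index is $2$. This contradicts Theorem~\ref{thm1}.
\end{proof}

The bound is attained for every $h\ge0$ by $f=r^{h+4}\cos h\theta$, for which $b(o)=2h$ and $\ind(o)=1-h/2$.

\end{document}
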